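\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\newtheorem{cit}[theorem]{Citation}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Field}{\mathbb{F}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}

\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Stab}{Stab}

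\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\defeq}{\mathrel{\mathop{:}}=}

\begin{document}

\title[The failure of virtual quasi-fibering]{Singular hypersurfaces,\\ and the failure of virtual quasi-fibering for hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Agol's virtual fibering theorem says that every first cohomology class of a closed hyperbolic $3$-manifold becomes a limit of fibered classes in some finite cover.
We prove that this statement is false in every odd dimension $n\ge 5$.
Each closed arithmetic hyperbolic $n$-manifold of simplest type has a finite cover carrying an open cone of classes that are not limits of fibered classes in any further finite cover.
This happens even though the homological version of Agol's theorem holds for these manifolds over every field.
As a consequence, their fundamental groups virtually map onto $\Z$ with a kernel that is a Poincar\'e duality group over every field, but whose Euler characteristic depends on the field.
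The obstruction is odd torsion in the links of singular hypersurfaces.
We detect it with a lower bound for a higher dimensional Thurston norm, coming from anisotropy in characteristic $2$, and we produce it using a height function on a hyperplane arrangement and a probabilistic argument.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

Let $M$ be a closed manifold.
A class in $H^1(M;\R)$ is \emph{fibered} if it is represented by a closed $1$-form without zeros.
For an integral class, this means that it is induced by a fiber bundle $M\to S^1$.
If $M$ is aspherical, then the kernel of such a class, viewed as a map $\pi_1(M)\to\Z$, has a finite classifying space.
In particular the kernel is of \emph{type $\FP$}, meaning that its trivial module $\Z$ has a finite resolution by finitely generated projective modules.
Asking only for a resolution that is finitely generated up to degree $m$ defines \emph{type $\FP_m$}, and replacing $\Z$ by a commutative ring $R$ defines \emph{types $\FP(R)$ and $\FP_m(R)$}.

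\begin{definition*}
A class $\varphi\in H^1(M;\R)$ is \emph{quasi-fibered} if it is a limit of fibered classes.
It is \emph{virtually quasi-fibered} if its pullback to some finite cover of $M$ is quasi-fibered.
\end{definition*}

Thurston asked whether every hyperbolic $3$-manifold has a finite cover that fibers over the circle.
Agol answered this by proving that every class on a closed hyperbolic $3$-manifold is virtually quasi-fibered \cite[Theorem~5.1]{Agol08}, \cite{Agol13}.
This stronger statement describes how the fibration is found: one begins with an arbitrary class, and improves it by smaller and smaller perturbations in a tower of covers.
In even dimensions the Euler characteristic rules out fibering, so the natural question is the following.

\begin{question*}
Does Agol's theorem extend to closed hyperbolic manifolds of odd dimension $n\ge 5$ with virtually special fundamental group?
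\end{question*}

Recent work has pointed towards a positive answer.
Jankiewicz--Norin--Wise \cite{JNW21} introduced a game that produces maps to $\Z$ with finitely generated kernel on finite index subgroups of right-angled Coxeter groups, and Schesler--Zaremsky \cite{SZ21} extended it to higher finiteness properties.
Italiano--Martelli--Migliorini \cite{IMM23} used a version of the game to find cusped hyperbolic $5$-manifolds that fiber, and there are now examples in dimension $7$ as well \cite{Guo26}.
On the algebraic side, Kielak \cite{Kielak20} and Fisher \cite{Fisher24} showed that Agol's perturbation argument works for any residually finite rationally solvable (RFRS) group with a finite classifying space whose $L^2$-Betti numbers over a field $\Field$ vanish, provided that ``fibered'' is replaced by ``with kernel of type $\FP(\Field)$''.
Fisher--Italiano--Kielak \cite{FIK25} treated all fields at once.
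Kielak proposed a program for the virtual fibering of odd dimensional hyperbolic manifolds along these lines \cite[Section~4.2]{Kielak25}, and Chen \cite{Chen26} has just completed its first step by proving the required vanishing over every field.
Thus the answer to the question is yes over every field.
The next step of the program is to pass from fields to $\Z$.

We show that the answer is no, and that the failure occurs at this step.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $n=2k+1\ge 5$.
Every closed arithmetic hyperbolic $n$-manifold of simplest type has a finite cover $M$ with a non-empty open cone $\mathcal{U}\subseteq H^1(M;\R)$ in which no class is virtually quasi-fibered.
In fact, for every finite cover $M'\to M$, the pullback of $\mathcal{U}$ has a neighborhood in $H^1(M';\R)$ containing no rational class with kernel of type $\FP_k$.
\end{theorem*}

Such manifolds exist in every dimension, and their fundamental groups are virtually special \cite{BHW11}.
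Running the argument of Kielak and Fisher inside $\mathcal{U}$ yields normal subgroups that look like fiber groups over each individual field, but for which different fields disagree about the size of the fiber.

\begin{theorem*}[Theorem~\ref{thm:kernels}]
Let $n=2k+1\ge 5$, let $p$ be an odd prime, and let $\Gamma$ be the fundamental group of a closed arithmetic hyperbolic $n$-manifold of simplest type.
Then a finite index subgroup of $\Gamma$ maps onto $\Z$ with a kernel $N$ such that
\begin{enumerate}
\item over every field $\Field$, the group $N$ is of type $\FP(\Field)$ and satisfies Poincar\'e duality of dimension $n-1$,
\item the Euler characteristics of $H_*(N;\Field_2)$ and $H_*(N;\Field_p)$ are different, and
\item $N$ is not of type $\FP_k$.
\end{enumerate}
\end{theorem*}

For example, when $n=5$ we get a normal subgroup of a cocompact lattice in $\SO(5,1)$ that is a $4$-dimensional Poincar\'e duality group over every field and is not finitely presented.

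Let us compare this with earlier negative results.
Avramidi--Okun--Schreve \cite{AOS21,AOS24} constructed odd dimensional closed aspherical manifolds with virtually special fundamental group that do not virtually fiber, using non-vanishing of $L^2$-Betti numbers over $\Field_p$.
Peng constructed an aspherical $7$-manifold where the obstruction is finite presentability (see \cite[Remark~1.4]{Chen26}).
These manifolds are built to contain an obstruction, and none of them has constant curvature.
Groups of type $\FP_2$ over all fields but not over $\Z$ were found by Kropholler \cite{Kropholler21}, again by a tailor-made construction.
The kernels in \cite{SZ21} that are of type $\F_2$ but not $\FP_3$ already fail to be of type $\FP_3(\Q)$.

Our proof compares two versions of the Thurston norm.
For each field $\Field$ there is a twisted $L^2$-Euler characteristic $\chi_\Field\colon H^1(M;\R)\to\R$.
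It is continuous, it is multiplicative in finite covers, and on an integral fibered class it equals the Euler characteristic of the fiber.
So it is enough to find one class on which $\chi_{\Field_2}$ and $\chi_{\Field_p}$ differ.
Our class is dual to a \emph{wall}, which roughly means a quasiconvex aspherical hypersurface with isolated cone singularities (Definition~\ref{def:wall}).
To a wall $\Sigma$ we attach an integer $r(\Sigma)$, which involves only rational Betti numbers, and integers $\tau_p(\Sigma)$, which measure the $p$-torsion in $H_{k-1}$ of the links of the singular points.

\begin{theorem*}[Theorem~\ref{thm:norm}]
Let $\varphi$ be dual to a wall $\Sigma$ whose group is a retract of $\pi_1(M)$.
Then $\abs{\chi_{\Field_p}(\varphi)}\le r(\Sigma)-\tau_p(\Sigma)$ for every prime $p$, with equality for $p=2$.
\end{theorem*}

The main point here is the equality.
It is a higher dimensional counterpart of the fact that a surface onto which a $3$-manifold retracts minimizes the Thurston norm.
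We prove it by adapting Choi's diagonal argument \cite{Choi26} to show that the intersection form of a wall is anisotropic in characteristic $2$, and then showing that anisotropy passes from a retract to the ambient group.
It then remains to construct a wall with $\tau_2=0$ and $\tau_p>0$.
We find one in a level set of a height function that counts crossings of hyperplanes, much like the height functions in \cite{JNW21,SZ21}.
Every subfamily of a certain finite family of hyperplanes may contribute links to this level set, and a random choice lets us control all of them simultaneously.

We stress that we do not decide whether these manifolds virtually fiber.
What we show is that a fibration cannot be obtained by perturbing an arbitrary class, and that a kernel that is a Poincar\'e duality group over all fields need not be one over $\Z$.
We also point out that two of our inputs are recent preprints: Chen's theorem (Citation~\ref{cit:chen}), which in turn uses work of Goel on $L$-values, and a theorem of Choi (Citation~\ref{cit:choi}).

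Here is an outline of the paper.
Sections~\ref{sec:division} and~\ref{sec:lattices} contain background on division rings and on arithmetic lattices, and the latter also extends Chen's vanishing above the middle degree to quasiconvex subgroups.
Section~\ref{sec:walls} introduces walls and proves the upper bound in Theorem~\ref{thm:norm}, and Section~\ref{sec:anisotropy} proves the equality.
The random construction is in Section~\ref{sec:balls}, and in Section~\ref{sec:construction} we use it to build walls with torsion.
The main theorems are deduced in Section~\ref{sec:apps}.

\section{Background on division rings and fibering}\label{sec:division}

Let $\Field$ be a field and $G$ a residually torsion-free nilpotent group, for example a subgroup of a right-angled Artin group (RAAG).
The group algebra $\Field G$ embeds in its \emph{Hughes-free division ring} $\D_{\Field G}$, which we denote by $\D_G$ when the field is understood.
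We only need the following properties.

\begin{cit}\cite{Hughes70,Jaikin21,Grater20}\label{cit:D}
\begin{enumerate}
\item Every element of $\D_G$ is an entry of the inverse of a square matrix over $\Field G$. The map $g\mapsto g^{-1}$ extends to an $\Field$-linear anti-involution $a\mapsto a^*$ of $\D_G$. For $K\le G$, the division subring generated by $\Field K$ is $\D_K$.
\item (Universality) For any homomorphism from $\Field G$ to a division ring $\mathcal{E}$, the rank over $\mathcal{E}$ of a matrix over $\Field G$ is at most its rank over $\D_G$.
\item If $N$ is normal in $G$ and $G/N$ is poly-$\Z$, then $\D_N$ and $G$ generate a crossed product $\D_N*(G/N)$, whose Ore division ring of fractions is $\D_G$.
\item If $G'\le G$ has finite index, then a set of coset representatives is a basis of $\D_G$ over $\D_{G'}$.
\item If $G$ is finitely generated, then for any finite set of matrices over $\Field G$ there is a torsion-free nilpotent quotient $Q$ of $G$ such that these matrices have the same ranks over $\D_Q$ as over $\D_G$.
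\end{enumerate}
\end{cit}

Left multiplication makes $\D_G$ a local system on any space $X$ with a map to a classifying space of $G$, and $H_*(X;\D_G)$ and $H^*(X;\D_G)$ are then right $\D_G$-vector spaces.
For a finite pair of complexes, $H_j$ and $H^j$ have the same dimension, and the alternating sum of these dimensions is the Euler characteristic.
If the map factors through a classifying space of $K\le G$, then $H_*(X;\D_G)=H_*(X;\D_K)\otimes_{\D_K}\D_G$.
We write
\[
b_j^{(2)}(G;\Field)\defeq\dim H_j(G;\D_{\Field G})\text{.}
\]
By Citation~\ref{cit:D}(4), all these dimensions are multiplied by $[G:G']$ when we pass to the cover corresponding to a finite index subgroup $G'$.

\subsection{Twisted Euler characteristics}

For the rest of this section, $M$ is a closed, oriented, aspherical $n$-manifold, and $G=\pi_1(M)$ is residually torsion-free nilpotent.
For $\varphi\in H^1(M;\Z)$ let $M_\varphi\to M$ be the associated cover with deck group $\Z$, which is connected if and only if $\varphi\colon G\to\Z$ is onto.

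\begin{definition}[Twisted Euler characteristic]
Suppose $H_*(M;\D_{\Field G})=0$.
For $\varphi\in H^1(M;\Z)$ set
\[
\chi_\Field(\varphi)\defeq\sum_j(-1)^j\dim H_j(M_\varphi;\D_{\Field G})\text{.}
\]
\end{definition}

For $\Field=\Q$ this is the invariant of Friedl--L\"uck \cite{FL19}, which for hyperbolic $3$-manifolds is the negative of the Thurston norm.
Its standard properties hold over any field.

\begin{lemma}\label{lem:chi}
Suppose $H_*(M;\D_{\Field G})=0$.
\begin{enumerate}
\item The space $H_*(M_\varphi;\D_G)$ is finite dimensional.
\item The function $\chi_\Field$ extends continuously to $H^1(M;\R)$, with $\chi_\Field(c\varphi)=\abs{c}\chi_\Field(\varphi)$ for $c\in\R$.
\item Pulling a class back to a cover of degree $d$ multiplies $\chi_\Field$ by $d$.
\item If $\varphi\colon G\to\Z$ is onto and its kernel $N$ is of type $\FP(\Field)$, then $\chi_\Field(\varphi)=\sum_j(-1)^j\dim_\Field H_j(N;\Field)$.
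\end{enumerate}
\end{lemma}

\begin{proof}
For $c\ge 1$ the space $M_{c\varphi}$ consists of $c$ copies of $M_\varphi$, and for $\varphi=0$ the homology vanishes.
So suppose $\varphi$ is onto, with kernel $N$.
Then $H_*(M_\varphi;\D_N)$ is the homology of $M$ with coefficients in the skew Laurent polynomial ring $\D_N*\Z$.
This is a principal ideal domain with division ring of fractions $\D_G$, so the homology is a finitely generated torsion module, which gives (1).

Let $N_0$ be the kernel of the map from $G$ to $H\defeq H_1(G;\Z)/\text{torsion}$.
Represent the Reidemeister torsion of $M$ over $\D_G$ as $ab^{-1}$, with $a,b\in\D_{N_0}*H$.
Diagonalizing the boundary maps over $\D_N*\Z$ shows that, up to a sign fixed by conventions, $\chi_\Field(\varphi)$ is the difference of the degrees of $a$ and $b$ as Laurent polynomials.
The degree of $a$ is the maximum minus the minimum of $\varphi$ on the support of $a$, which is a finite subset of $H$ independent of $\varphi$, and likewise for $b$.
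This gives (2).
Part (3) follows from Citation~\ref{cit:D}(4) and continuity.

For (4), let $e$ be an idempotent matrix over $\Field N$.
Applying universality to both $e$ and $1-e$, we see that $e$ has the same rank over $\D_N$ as under the augmentation $\Field N\to\Field$.
Hence a finite projective resolution gives the same Euler characteristic with either choice of coefficients.
\end{proof}

\subsection{Finiteness properties of kernels}

For a commutative ring $R$, let $\Sigma^m(G;R)\subseteq H^1(G;\R)\setminus\{0\}$ be the homological Bieri--Neumann--Strebel--Renz invariant.

\begin{cit}\cite{BR88}, \cite[Section~5]{Fisher24}\label{cit:sigma}
The set $\Sigma^m(G;R)$ is an open cone, and restriction to a finite index subgroup $G'$ maps it into $\Sigma^m(G';R)$.
A non-zero rational class $\varphi$ has kernel of type $\FP_m(R)$ if and only if $\pm\varphi\in\Sigma^m(G;R)$.
Moreover the following are equivalent:
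\begin{enumerate}
\item $\varphi\in\Sigma^m(G;R)$.
\item The homology of $G$ with coefficients in the Novikov completion of $RG$ with respect to $\varphi$ vanishes in degrees at most $m$.
\item The identity of $R$ lifts to an endomorphism of the $RG$-complex $C_*(\widetilde{M};R)$ that strictly raises the $\varphi$-valuation of each cell of dimension at most $m$.
\end{enumerate}
\end{cit}

The next result is the algebraic form of Agol's theorem.

\begin{cit}\cite[Theorem~5.2]{Kielak20}, \cite[Theorem~5.2]{Fisher24}\label{cit:KF}
Suppose $G$ is RFRS and $H_*(M;\D_{\Field G})=0$.
Then there is a finite index subgroup $G'\le G$ such that the restriction of every class in $H^1(G;\R)$ is a limit of classes $\psi\in H^1(G';\R)$ with $\pm\psi\in\Sigma^n(G';\Field)$.
\end{cit}

Our obstruction comes from the following well known consequence of duality (compare \cite{HK07}).

\begin{lemma}\label{lem:half}
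Let $n=2k+1$ and let $\varphi\colon G\to\Z$ be onto, with kernel $N$ of type $\FP_k$.
Then $N$ is of type $\FP$.
In particular the Euler characteristic of $H_*(N;\Field)$ does not depend on $\Field$.
\end{lemma}

\begin{proof}
The integral Novikov complexes of $\pm\varphi$ are free and exact in degrees at most $k$, so they split there, and their duals are also exact in degrees at most $k$.
By Poincar\'e duality, the Novikov homology of $\mp\varphi$ vanishes in degrees at least $k+1$.
Thus $N$ is of type $\FP_n$, and it has cohomological dimension at most $n$.
\end{proof}

\section{Background on arithmetic lattices}\label{sec:lattices}

From now on, $n=2k+1$ with $k\ge 2$.
Let $\Bbbk$ be a totally real number field with ring of integers $\mathcal{O}$.
Let $\langle\cdot,\cdot\rangle$ be an $\mathcal{O}$-valued symmetric bilinear form on $\mathcal{O}^{n+1}$ that has signature $(n,1)$ at one real place and is positive definite at the others.
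Using the first place, we view $\Hyp^n$ as a sheet of the hyperboloid $\langle x,x\rangle=-1$.
A lattice is \emph{arithmetic of simplest type} if, up to conjugacy, it is commensurable with the group of integral isometries of such a form.
It is cocompact if and only if the form is anisotropic over $\Bbbk$.
We fix a cocompact lattice of this kind for the rest of the paper.

A \emph{rational hyperplane} is a hyperplane $v^\perp\cap\Hyp^n$ with $v\in\mathcal{O}^{n+1}$, and a \emph{rational flat} is $\Hyp^n$ or a non-empty intersection of rational hyperplanes.
The stabilizer of a rational flat acts cocompactly on it, and the rational hyperplanes of a rational flat are dense among all its hyperplanes.

\begin{cit}\cite{BHW11,HW08,Agol08,Agol13,Minasyan06}\label{cit:special}
The lattice has a torsion-free finite index subgroup $\Gamma_0$, consisting of orientation preserving integral isometries, that is RFRS and embeds in a RAAG, and such that the following holds for each finite index subgroup $\Gamma\le\Gamma_0$.
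Every quasiconvex subgroup of $\Gamma$ is a retract of a finite index subgroup of $\Gamma$, and every double coset $KgK'$ of quasiconvex subgroups is closed in the profinite topology.
\end{cit}

\begin{cit}\cite[Theorem~1.1]{Chen26}\label{cit:chen}
If $\Lambda$ is the fundamental group of a closed hyperbolic $d$-manifold and is virtually RFRS, then $b_j^{(2)}(\Lambda;\Field)=0$ for every field $\Field$ and every $j$ with $2j\ne d$.
\end{cit}

In particular $\chi_\Field$ is defined, for every field $\Field$, on every finite cover of $\Hyp^n/\Gamma_0$.
We need the vanishing above the middle degree for subgroups as well.
We obtain it by cutting along hyperplanes, following the method of \cite{OS16,AOS24}.

\begin{proposition}\label{prop:vanishing}
If $K\le\Gamma_0$ is quasiconvex, then $b_j^{(2)}(K;\Field)=0$ for every field $\Field$ and every $j>k$.
\end{proposition}

\begin{proof}
We show by induction on $d$ that if $K$ preserves a $d$-dimensional rational flat $P$, then $b_j^{(2)}(K;\Field)=0$ whenever $2j>d$.
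For $d=0$ the group is trivial.
Let $d\ge 1$, let $\Lambda=\Stab_{\Gamma_0}(P)$, and let $C\subseteq P$ be a non-empty closed convex set on which $K$ acts cocompactly.

Suppose $y\in P$ is at distance $2$ from $C$.
The perpendicular bisector of the shortest segment from $y$ to $C$ is at distance $1$ from a half-space containing $C$.
So a nearby rational hyperplane of $P$ misses $C$ and separates it from a neighborhood of $y$.
By cocompactness there are rational hyperplanes $H_1,\dots,H_s$ of $P$, disjoint from $C$, such that the component $\Omega$ of $P\setminus\bigcup_i KH_i$ containing $C$ lies within distance $2$ of $C$.

By separability, there is a finite index normal subgroup $\Lambda_0\le\Lambda$ such that each $H_i$ projects to an embedded two-sided hypersurface in $P/\Lambda_0$.
The same then holds for all $\Lambda$-translates of the $H_i$.
Replacing $K$ by $K\cap\Lambda_0$, and adding finitely many translates to the list of the $H_i$, we may assume $K\le\Lambda_0$.
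The set of $\lambda\in\Lambda$ such that some $\lambda H_i$ meets $C$ is a finite union of double cosets $Kg\Stab_\Lambda(H_i)$, and does not contain the identity.
Hence it is disjoint from a finite index normal subgroup $\Lambda_1$ of $\Lambda$ contained in $\Lambda_0$, and so it is disjoint from $K_0\defeq K\Lambda_1$.

Let $C_i$ be the component of $P\setminus K_0H_i$ containing $C$, and let $K_i$ be the stabilizer of $C_i$ in $K_{i-1}$.
The stabilizer of $C_i$ in $K_0$ acts cocompactly on the convex set $\overline{C_i}$.
Finite intersections of quasiconvex subgroups are quasiconvex, so each $K_i$ is quasiconvex.
The group $K_{i-1}$ acts on the tree dual to the disjoint hyperplanes $K_0H_i$, with $K_i$ as a vertex stabilizer.
The edge stabilizers are quasiconvex and preserve rational flats of dimension $d-1$.
So for $2j>d$, the induction hypothesis and the Mayer--Vietoris sequence show that
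\[
H_j(K_i;\D_{\Gamma_0})\to H_j(K_{i-1};\D_{\Gamma_0})
\]
is injective.
Citation~\ref{cit:chen} applies to $K_0$, so $b_j^{(2)}(K_s;\Field)=0$.
Finally, $K_s$ contains $K$ and preserves $\bigcap_i C_i$, which lies between $C$ and $\Omega$.
Thus $K$ has finite index in $K_s$, and we are done.
\end{proof}

\section{Walls}\label{sec:walls}

In this section and the next, $G$ is a finite index subgroup of $\Gamma_0$ and $M=\Hyp^n/G$.

\begin{definition}[Wall]\label{def:wall}
Let $M^\circ$ be obtained from $M$ by deleting the interiors of finitely many disjoint embedded closed round balls.
Let $\Sigma\subseteq M^\circ$ be a compact, connected, properly embedded, bicollared hypersurface that is a subcomplex of some triangulation.
Let $\widehat{\Sigma}$ be the result of attaching a cone to each component of $\partial\Sigma$, and map $\widehat{\Sigma}$ to $M$ by sending the cones into the deleted balls.
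We call $\Sigma$ a \emph{wall} if $\widehat{\Sigma}$ is aspherical and $\pi_1(\widehat{\Sigma})\to G$ is injective with quasiconvex image.
This image $K$ is the \emph{group} of the wall.
The \emph{dual class} of $\Sigma$ is its Poincar\'e dual in $H^1(M^\circ;\Z)=H^1(M;\Z)$.
\end{definition}

Note that $\Sigma$ is an oriented $2k$-manifold.
Set
\[
r(\Sigma)\defeq(-1)^k\chi(\Sigma)-\sum_{j\ge k}(-1)^{j-k}\dim H_j(\partial\Sigma;\Q)\text{.}
\]
For a prime $p$, let $\tau_p(\Sigma)$ be the number of cyclic summands in the $p$-primary torsion of $H_{k-1}(\partial\Sigma;\Z)$.
For $\D=\D_{\Field_pK}$ or $\D=\D_{\Field_pG}$, define
\[
I(\Sigma;\D)\defeq\coker\bigl(H_k(\partial\Sigma;\D)\to H_k(\Sigma;\D)\bigr)\text{.}
\]
This is the middle intersection homology of $\widehat{\Sigma}$, and the torsion counted by $\tau_p$ is the local obstruction to integral duality found by Goresky--Siegel \cite{GS83}.
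We will not need that theory.

\begin{lemma}\label{lem:rank}
We have $H_j(\Sigma;\D)=0$ and $H^j(\Sigma;\D)=0$ for $j<k$, and
\[
\dim I(\Sigma;\D)=r(\Sigma)-\tau_p(\Sigma)\text{.}
\]
\end{lemma}

\begin{proof}
For $j\ge 2$ we have $H_j(\Sigma,\partial\Sigma;\D)=H_j(\widehat{\Sigma};\D)=H_j(K;\D)$, and this vanishes for $j>k$ by Proposition~\ref{prop:vanishing}.
Poincar\'e--Lefschetz duality gives the first claim.
The exact sequence of the pair shows that $H_j(\partial\Sigma;\D)\to H_j(\Sigma;\D)$ is bijective for $j>k$ and injective for $j=k$.
The local system is trivial on $\partial\Sigma$, so
\[
\chi(\Sigma)=(-1)^k\dim I(\Sigma;\D)+\sum_{j\ge k}(-1)^j\dim H_j(\partial\Sigma;\Field_p)\text{.}
\]
If $t_j$ is the number of cyclic summands in the $p$-primary torsion of $H_j(\partial\Sigma;\Z)$, then $\dim H_j(\partial\Sigma;\Field_p)=\dim H_j(\partial\Sigma;\Q)+t_j+t_{j-1}$.
In the alternating sum all the $t_j$ cancel, except for $t_{k-1}=\tau_p(\Sigma)$.
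\end{proof}

Let $\varphi$ be the dual class of $\Sigma$, and let $M_\varphi^\circ\subseteq M_\varphi$ be the preimage of $M^\circ$.
It is obtained by cutting $M^\circ$ along $\Sigma$ and gluing together copies of the result indexed by $\Z$.
Fix one lift of $\Sigma$ and call it $\Sigma$ again.
It divides $M_\varphi^\circ$ into two halves $U_-$ and $U_+$, with $U_-\cap U_+=\Sigma$.

\begin{proposition}\label{prop:upper}
Let $\D=\D_{\Field_pG}$.
Then $H_j(M_\varphi;\D)=0$ for $j\ne k$, and the inclusion of $\Sigma$ induces a surjection $I(\Sigma;\D)\to H_k(M_\varphi;\D)$.
\end{proposition}

\begin{proof}
First let $j\le k$.
Then $H_j(M_\varphi^\circ;\D)=H_j(M_\varphi;\D)$.
This space is finite dimensional, so it is carried by a compact subset of $M_\varphi^\circ$.
The deck group acts on it by automorphisms, and can move the compact subset into either half.
Hence $H_j(U_-;\D)$ and $H_j(U_+;\D)$ both surject onto it, and by Mayer--Vietoris so does $H_j(\Sigma;\D)$.
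For $j<k$ the latter vanishes by Lemma~\ref{lem:rank}.
For $j=k$, the classes coming from $\partial\Sigma$ die in the balls, so the surjection factors through $I(\Sigma;\D)$.

Now let $j>k$.
Let $S\subseteq M_\varphi$ be the union of $\Sigma$ and the closed balls that meet it.
Let $V_\pm$ be the union of $U_\pm$ and all the balls that meet $U_\pm$.
Then $V_-\cup V_+=M_\varphi$ and $V_-\cap V_+=S$, and the same argument shows that $H_j(S;\D)$ surjects onto $H_j(M_\varphi;\D)$.
The space $S$ is homotopy equivalent to a wedge of $\widehat{\Sigma}$ and some circles, so $H_j(S;\D)=H_j(K;\D)=0$.
\end{proof}

\section{Anisotropy in characteristic two}\label{sec:anisotropy}

Throughout this section the ground field is $\Field_2$.
Our goal is to show that the surjection in Proposition~\ref{prop:upper} is then an isomorphism, provided $K$ is a retract of $G$.

The pairing $(a,b)\mapsto a^*b$ on $\D_G$ is invariant under left multiplication by $G$.
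It therefore defines a Hermitian intersection form $\lambda$ on $H_k(\Sigma;\D_G)$.
Classes coming from $\partial\Sigma$ pair trivially with everything, so $\lambda$ descends to $I(\Sigma;\D_G)$.
The same holds over $\D_K$, and the form over $\D_G$ is obtained from the one over $\D_K$ by extending scalars.
A form is \emph{anisotropic} if $\lambda(z,z)\ne 0$ for all $z\ne 0$.

\subsection{The intersection form of a wall}

\begin{cit}\cite[Lemma~3.1 and Theorem~3.5]{Choi26}\label{cit:choi}
Let $K$ be a subgroup of a RAAG, and let $T=\D_K\otimes_{\Field_2}\D_K$ with the diagonal action.
Then $H_j(K;T)=0$ for $j>0$, and $a\otimes b\mapsto a^*b$ induces an isomorphism $H_0(K;T)\to\D_K$.
\end{cit}

Choi uses this to prove that closed aspherical manifolds with such fundamental groups have no cohomology with coefficients in $\D_K$ below the middle degree \cite[Propositions~4.4 and~4.5]{Choi26}.
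We run his argument in the middle degree, and in the presence of boundary.

\begin{proposition}\label{prop:anisotropic}
For any wall $\Sigma$, the form $\lambda$ on $I(\Sigma;\D_K)$ is anisotropic.
\end{proposition}

\begin{proof}
Write $\D=\D_K$, and let $E$ be the set of cone points of $\widehat{\Sigma}$.
Duality and excision give $H^j(\Sigma;T)\cong H_{2k-j}(\widehat{\Sigma},E;T)$.
Since $\widehat{\Sigma}$ is aspherical, Citation~\ref{cit:choi} implies
\begin{equation}\label{eq:low}
H^j(\Sigma;T)=0\quad\text{for } j\le 2k-2\text{.}
\end{equation}
It also implies that $H_1(\widehat{\Sigma},E;T)$ injects into $H_0(E;T)=H_0(\partial\Sigma;T)$, which by duality says that
\begin{equation}\label{eq:next}
H^{2k-1}(\Sigma;T)\to H^{2k-1}(\partial\Sigma;T)\quad\text{is injective.}
\end{equation}

Let $\sigma$ be the involution of $T$ that swaps the factors, and set $S=\ker(1+\sigma)$ and $J=(1+\sigma)T\subseteq S$.
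The map $x\mapsto x\otimes x$ induces an isomorphism $\D\to S/J$ of $\Field_2K$-modules, as one sees by choosing an $\Field_2$-basis of $\D$.
So we have exact sequences
\[
0\to S\to T\to J\to 0\quad\text{and}\quad 0\to J\to S\to\D\to 0\text{.}
\]
We claim that $H^j(\Sigma;S)=0$ for $j\le k$.
For $j=0$ this follows from~\eqref{eq:low}.
Suppose it holds for some $j<k$.
The second sequence and Lemma~\ref{lem:rank} give $H^j(\Sigma;J)=0$.
Since $j+1\le k\le 2k-2$, the first sequence and~\eqref{eq:low} then give $H^{j+1}(\Sigma;S)=0$, which proves the claim.

Now suppose $z\in H_k(\Sigma;\D)$ satisfies $\lambda(z,z)=0$.
Let $a\in C^k(\Sigma,\partial\Sigma;\D)$ be a simplicial cocycle dual to $z$.
As $\Sigma$ is connected and $\pi_1(\Sigma)\to K$ is onto, we have
\[
H^{2k}(\Sigma,\partial\Sigma;T)\cong H_0(\Sigma;T)=H_0(K;T)\cong\D\text{,}
\]
and the class of $a\smile a$ corresponds to $\lambda(z,z)$.
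Thus $a\smile a=\delta w_0$ for a cochain $w_0$ that vanishes on $\partial\Sigma$.

For $0\le i\le k$, let $c_i=a\smile_i a\in C^{2k-i}(\Sigma,\partial\Sigma;T)$ be Steenrod's cup-$i$ square \cite{Steenrod47}.
Then $c_0=a\smile a$, we have $\delta c_i=(1+\sigma)c_{i-1}$ for $i\ge 1$, and $c_k$ takes the value $a(e)\otimes a(e)$ on each $k$-simplex $e$.
For $1\le i\le k$ we inductively construct cocycles
\[
b_i\defeq c_i+(1+\sigma)w_{i-1}\in C^{2k-i}(\Sigma;T)\text{,}
\]
and, when $i<k$, cochains $w_i$ with $\delta w_i=b_i$.
The cochain $b_i$ is a cocycle because $\delta w_{i-1}$ differs from $c_{i-1}$ by a cochain with values in $J$, which $1+\sigma$ kills.
The cocycle $b_1$ vanishes on $\partial\Sigma$, so $w_1$ exists by~\eqref{eq:next}.
For $i\ge 2$, the cochain $w_i$ exists by~\eqref{eq:low}.

The final cocycle $b_k$ takes values in $S$, and its image under $S\to\D$ is $a$.
Since $H^k(\Sigma;S)=0$, the class of $a$ vanishes in $H^k(\Sigma;\D)$.
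Dually, $z$ vanishes in $H_k(\Sigma,\partial\Sigma;\D)$, so it comes from $\partial\Sigma$.
\end{proof}

\subsection{Retractions}

Anisotropy is usually lost under extension of scalars.
A retraction prevents this.

\begin{proposition}\label{prop:ascent}
Let $G$ be finitely generated and residually torsion-free nilpotent, and let $\rho\colon G\to K$ be a retraction onto a subgroup.
Let $h$ be a square matrix over $\D_K$ with $v^*hv\ne 0$ for every non-zero column $v$ over $\D_K$.
Then $v^*hv\ne 0$ for every non-zero column $v$ over $\D_G$.
\end{proposition}

\begin{proof}
Let $\eta\colon G\to Q$ be a torsion-free nilpotent quotient, and set $\mathcal{E}_Q=\D_{K\times Q}$.
By Citation~\ref{cit:D}(3), this is the Ore division ring of fractions of the group ring $\D_K[Q]$.
The homomorphism $(\rho,\eta)$ induces a map $\theta_Q\colon\Field_2G\to\mathcal{E}_Q$.
Since $(\rho,\eta)$ is injective on $K$, the restriction of $\theta_Q$ to $\Field_2K$ extends to an embedding $\iota_Q\colon\D_K\to\mathcal{E}_Q$.

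We first show that $\iota_Q(h)$ is anisotropic, by induction on the Hirsch length of $Q$.
For trivial $Q$ this is the hypothesis.
Otherwise choose a central element $c\ne 1$ such that $Q'=Q/\langle c\rangle$ is torsion-free, and let $\pi=1-c$.
This is a central element of $\D_K[Q]$, no non-zero element is divisible by all its powers, and the quotient by $\pi$ is the domain $\D_K[Q']$.
So the order of divisibility by $\pi$ extends to a discrete valuation on $\mathcal{E}_Q$, whose valuation ring $V$ has residue division ring $\mathcal{E}_{Q'}$.
As $\pi^*=c^{-1}\pi$, the ring $V$ is stable under the involution, and reduction commutes with the involution.

If a matrix $A$ over $\Field_2K$ is invertible over $\D_K$, then $\theta_Q(A)$ has invertible reduction $\theta_{Q'}(A)$, and so is invertible over the local ring $V$.
By Citation~\ref{cit:D}(1), it follows that $\iota_Q$ takes values in $V$ and reduces to $\iota_{Q'}$.
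Now suppose $v\ne 0$ and $v^*\iota_Q(h)v=0$.
After multiplying by a power of $\pi$, we may assume that $v$ has entries in $V$ and non-zero reduction.
This reduction is isotropic for $\iota_{Q'}(h)$, contrary to the induction hypothesis.

Next suppose that $v^*hv=0$ for a non-zero column $v$ over $\D_G$.
We may assume that some entry of $v$ is $1$.
Write the other entries as entries of inverses of matrices $A_1,\dots,A_l$ over $\Field_2G$.
By Citation~\ref{cit:D}(5) we can choose $Q$ so that all the $A_i$ are invertible over $\D_Q$.
By universality of $\mathcal{E}_Q$, applied to the projection $K\times Q\to Q$, the matrices $\theta_Q(A_i)$ are invertible.

Let $\mathcal{R}$ be the universal localization of $\Field_2G$ at the set of all square matrices whose image under $\theta_Q$ is invertible.
This is a local ring, whose maximal ideal is the kernel of the induced map $\mathcal{R}\to\mathcal{E}_Q$ \cite[Section~7.2]{Cohn06}.
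By universality of $\D_G$ there is also an induced map $\mathcal{R}\to\D_G$.
Its kernel is a proper ideal, and so lies in the kernel of $\mathcal{R}\to\mathcal{E}_Q$.
The set of inverted matrices is closed under conjugate transposition, so $\mathcal{R}$ has an involution compatible with both maps.
This set contains the $A_i$, and also every matrix over $\Field_2K$ that is invertible over $\D_K$.
Hence $v$ lifts to a column $\tilde{v}$ over $\mathcal{R}$ with an entry equal to $1$, and $h$ lifts to a matrix $\tilde{h}$ whose image in $\mathcal{E}_Q$ is $\iota_Q(h)$.
The element $\tilde{v}^*\tilde{h}\tilde{v}$ vanishes in $\D_G$, and hence in $\mathcal{E}_Q$.
This contradicts the anisotropy of $\iota_Q(h)$.
\end{proof}

\begin{theorem}[The norm of a wall]\label{thm:norm}
Let $\Sigma$ be a wall in $M$ whose group is a retract of $G$, and let $\varphi$ be its dual class.
Then for every prime $p$,
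\[
0\le(-1)^k\chi_{\Field_p}(\varphi)\le r(\Sigma)-\tau_p(\Sigma)\text{,}
\]
and for $p=2$ the second inequality is an equality.
\end{theorem}

\begin{proof}
The inequalities follow from Lemma~\ref{lem:rank} and Proposition~\ref{prop:upper}.
Let $\D=\D_{\Field_2G}$.
We must show that $I(\Sigma;\D)\to H_k(M_\varphi;\D)$ is injective.
Suppose $z\in H_k(\Sigma;\D)$ dies in $M_\varphi$, and hence in $M_\varphi^\circ$.
By Mayer--Vietoris, $z=z_-+z_+$ for classes $z_\pm\in H_k(\Sigma;\D)$ that die in $U_\pm$.
Now $U_\pm$ is a manifold whose boundary contains $\Sigma$, and the local system and its pairing are defined on all of $U_\pm$.
A cycle in the boundary that bounds in the manifold has self-intersection zero, so $\lambda(z_\pm,z_\pm)=0$.
By Propositions~\ref{prop:anisotropic} and~\ref{prop:ascent}, both $z_-$ and $z_+$ vanish in $I(\Sigma;\D)$.
\end{proof}

\section{Random families of balls}\label{sec:balls}

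Fix an odd prime $p$.
We now want a wall with $\tau_p>0$ and $\tau_2=0$.
The second requirement is the delicate one, since closing up a hypersurface with one prescribed singularity creates many other singularities.
In this section we find a configuration at infinity for which all of these will be harmless.

Given open round balls $U_1,\dots,U_m$ in $\R^{2k}\subseteq S^{2k}$, a subset $I\subseteq[m]\defeq\{1,\dots,m\}$, and $1\le s\le\abs{I}$, let $A_{I,s}$ be the set of points that lie in $U_i$ for at least $s$ indices $i\in I$.

\begin{proposition}\label{prop:balls}
There are balls $U_1,\dots,U_m$, with $m>n$, such that the following hold for them and for all sufficiently small perturbations of them.
\begin{enumerate}
\item The group $H_{k-1}(A_{[m],1};\Z)$ has an element of order $p$.
\item None of the groups $H_{k-1}(A_{I,s};\Z)$ has an element of order $2$.
\end{enumerate}
\end{proposition}

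The idea is to make each $A_{I,s}$ homologically equivalent to an open subset of the following manifold.

\begin{lemma}\label{lem:lens}
There is a compact smooth submanifold with boundary $T\subseteq\R^{2k}$, of dimension $k+1$, such that $H_{k-1}(T;\Z)$ has an element of order $p$, and $H_{k-1}(O;\Z)$ has no element of order $2$ for any open subset $O$ of the interior $T^\circ$.
\end{lemma}

\begin{proof}
Let $L$ be the lens space $L(p,1)$ with an open ball removed.
Since $p$ is odd, $L$ embeds smoothly in $\R^4$, by a theorem of Zeeman \cite{Zeeman65}.
As $\R\times S^{k-2}$ embeds in $\R^{k-1}$, the manifold $T=L\times S^{k-2}$ embeds in $\R^{k+2}\subseteq\R^{2k}$.
It is orientable, and the K\"unneth formula shows that $H_{k-1}(T;\Z)$ contains $\Z/p\Z$ and that $H_k(T;\Field_2)=0$.

Represent a class in $H_k(O;\Field_2)$ by a simplicial cycle in a fine triangulation of $T$.
This cycle is the mod $2$ boundary of a set of $(k+1)$-simplices.
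Give these simplices the orientation of $T$.
The integral boundary of their sum has the same support as the cycle, and reduces to it mod $2$.
Thus $H_k(O;\Z)\to H_k(O;\Field_2)$ is onto, which means that $H_{k-1}(O;\Z)$ has no element of order $2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:balls}]
Let $T_0\subseteq T^\circ$ be the complement of an open collar of $\partial T$.
For small $\varepsilon>0$ choose a maximal $\varepsilon$-separated subset $\{x_1,\dots,x_m\}$ of $T_0$, with respect to the Euclidean metric, so $m>n$.
Choose $u_1,\dots,u_m\in[0,1]$ independently and uniformly at random, and let $U_i$ be the open ball of radius $\varepsilon\sqrt{4+u_i}$ about $x_i$.
These balls cover $T_0$.

For non-empty $J\subseteq[m]$ write $U_J=\bigcap_{i\in J}U_i$.
Call $J$ \emph{small} if the points $x_i$ for $i\in J$ are pairwise within distance $5\varepsilon$.
If $J$ is not small, then even the closed balls indexed by $J$ have empty intersection.
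The size of a small set, and the number of small sets containing a given index, are bounded independently of $\varepsilon$.
For small $J$ put
\[
\Phi_J\defeq\min_{x\in\R^{2k}}\ \max_{i\in J}\ \bigl(\varepsilon^{-2}\abs{x-x_i}^2-4-u_i\bigr)\text{.}
\]
If $\Phi_J>0$, then the closed balls indexed by $J$ have empty intersection.
The minimum is attained in the convex hull of the centers, since projecting to this hull does not increase the distance to any center.
The hull lies within distance $O(\varepsilon^2)$ of $T^\circ$, and moving $x$ by this amount changes the expression in parentheses by $O(\varepsilon)$.
So there is a constant $C$, independent of $\varepsilon$, such that $U_J$ meets $T^\circ$ whenever $\Phi_J<-C\varepsilon$.

Adding $t$ to all the $u_i$ with $i\in J$ subtracts $t$ from $\Phi_J$.
Slicing the cube $[0,1]^J$ by lines parallel to its diagonal, we see that the event $\abs{\Phi_J}\le C\varepsilon$ has probability $O(\varepsilon)$.
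This event depends only on the $u_i$ with $i\in J$, so it shares variables with only boundedly many of the other such events.
By the Lov\'asz Local Lemma \cite[Chapter~5]{AS16}, for small $\varepsilon$ there is a choice of the $u_i$ for which none of these events occurs.
Fix such a choice.
Then every non-empty $U_J$ meets $T^\circ$, and this remains true after a small perturbation of the balls.

For small $\varepsilon$, the squared distance to $x_i$ is strictly convex along geodesics of $T^\circ$ near $x_i$, and this too survives a small perturbation.
Hence the sets $U_i\cap T^\circ$ are small geodesically convex sets, and their non-empty intersections are contractible.
So $U_J\cap T^\circ\to U_J$ is a homotopy equivalence for every $J$.
Each $A_{I,s}$ is a union of sets $U_J$, so by Mayer--Vietoris the inclusion $A_{I,s}\cap T^\circ\to A_{I,s}$ is an isomorphism on homology.
Now (2) follows from Lemma~\ref{lem:lens}.
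So does (1), since the homotopy equivalence $T_0\to T$ factors through $A_{[m],1}\cap T^\circ$.
\end{proof}

\section{Walls with torsion}\label{sec:construction}

\subsection{The model arrangement}

Identify $S^{2k}$ with $\partial\Hyp^n$.
After a small perturbation, each $U_i$ from Proposition~\ref{prop:balls} is the open ball at infinity of a half-space $\langle x,v_i\rangle>0$, with $v_i\in\mathcal{O}^{n+1}$.
We may also assume that any set of at most $n+1$ of the $v_i$ has non-singular Gram matrix.
Let $H_i=v_i^\perp\cap\Hyp^n$, co-oriented by $v_i$.
We call $H_1,\dots,H_m$ the \emph{model}, and we call a family of hyperplanes \emph{concurrent} if it has a common point in $\Hyp^n$.

Suppose some of the $H_i$ have a common point in $\Hyp^n\cup\partial\Hyp^n$.
Then their vectors span a positive semi-definite subspace.
By the assumption on Gram matrices, the vectors are linearly independent and their span is positive definite.
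This has the following consequences.
\begin{enumerate}[(a)]
\item A concurrent subfamily has at most $n$ members, which meet transversally, both in $\Hyp^n$ and at infinity. A point within distance $r$ of all its members is within a distance bounded in terms of $r$ of their intersection.
\item A non-concurrent subfamily has no common point at infinity. So for each $r$, the set of points within distance $r$ of all its members is bounded.
\end{enumerate}
Fix a point $o\in\Hyp^n$.
Choose $r_1$ such that every non-empty intersection of model hyperplanes passes within distance $r_1$ of $o$.
Choose $\beta(r)$ such that all the bounded sets in (b) lie in the closed ball $B(o,\beta(r))$.

For $1\le s\le\abs{I}$, let $L_{I,s}\subseteq\Hyp^n$ be the set where the $s$th largest of the numbers $\langle x,v_i\rangle$, $i\in I$, is zero.
Define $Y_{I,s}\subseteq S^{2k}$ by the same condition.
Near any point, the functions $\langle x,v_i\rangle$ that vanish there are part of a coordinate system, and in these coordinates $L_{I,s}$ and $Y_{I,s}$ are graphs in the direction $(1,\dots,1)$.
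Hence they are bicollared hypersurfaces, and $\overline{A_{I,s}}$ is a manifold with interior $A_{I,s}$ and boundary $Y_{I,s}$.

\begin{lemma}\label{lem:links}
The group $H_{k-1}(Y_{[m],1};\Z)$ has an element of order $p$, and none of the groups $H_{k-1}(Y_{I,s};\Z)$ has an element of order $2$.
\end{lemma}

\begin{proof}
Write $A=A_{I,s}$.
By Mayer--Vietoris and Alexander duality,
\[
H_{k-1}(Y_{I,s};\Z)\cong H_{k-1}(A;\Z)\oplus H_{k-1}(S^{2k}\setminus A;\Z)\cong H_{k-1}(A;\Z)\oplus H^k(A;\Z)\text{.}
\]
The two summands have isomorphic torsion subgroups, so Proposition~\ref{prop:balls} applies.
\end{proof}

\subsection{A periodic arrangement}

The next lemma is a variation on a congruence argument of Millson \cite{Millson76}.

\begin{lemma}\label{lem:charts}
For every $R>0$ there is a finite index subgroup $\Gamma\le\Gamma_0$ with the following properties.
The co-orientations of the $H_i$ extend $\Gamma$-invariantly to the family $\A=\{\gamma H_i\mid\gamma\in\Gamma,\ i\in[m]\}$.
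For each ball of radius $R$ there are $I\subseteq[m]$ and an isometry $g$ such that the members of $\A$ meeting the ball are exactly the $gH_i$ with $i\in I$, and $g$ either preserves all their co-orientations or reverses all of them.
\end{lemma}

\begin{proof}
Let $\Gamma$ consist of the elements of $\Gamma_0$ that are congruent to the identity modulo a large integer $q$.
Let $w\in\Gamma v_i$ and $w'\in\Gamma v_j$, and suppose their hyperplanes meet a common ball of radius $R$.
Then $\langle w,w'\rangle-\langle v_i,v_j\rangle$ lies in $q\mathcal{O}$.
It is bounded in terms of $R$ and the model at the first real place, and by Cauchy--Schwarz it is bounded at the others.
So for large $q$ it is zero.
If $i=j$, then $w-w'$ is isotropic, so $w=w'$.
If $i\ne j$, then $w$ and $w'$ are not proportional.

Thus each member of $\A$ has a well defined vector, which gives the co-orientation.
The vectors of the members meeting a ball of radius $R$ have the same Gram matrix as $(v_i)_{i\in I}$ for some $I$.
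This matrix has rank $\min(\abs{I},n+1)$, so by Witt's theorem a real linear isometry of the form takes one family of vectors to the other.
Either this isometry or its negative preserves $\Hyp^n$.
\end{proof}

We call such a $g$ a \emph{chart} for the ball.
From now on, a \emph{constant} is a number that depends only on the model.
We take $R$ large compared to the finitely many constants that will appear, and fix $\Gamma$ and $\A$ as in the lemma.

Call $x\in\Hyp^n$ \emph{deep} if the members of $\A$ meeting $B(x,r_1)$ are not concurrent.
For example $o$ is deep, since $m>n$.
Suppose $B(x,r)$ lies in a ball with chart $g$, and the members of $\A$ meeting $B(x,r)$ are not concurrent.
By the choice of $r_1$ and $\beta$,
\begin{equation}\label{eq:deep}
go\text{ is deep}\quad\text{and}\quad d(x,go)\le\beta(r)\text{.}
\end{equation}
It follows that two deep points within distance $R/2$ of each other are within distance $2\beta(r_1)$.
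So the deep points fall into bounded classes, and points in different classes are more than $R/2$ apart.
Since $\Gamma$ is torsion-free, it permutes the classes freely.
Choose $\Gamma$-equivariantly one point from each class, and call these points \emph{centers}.
The closed balls of radius $r_2\defeq\beta(r_1)+r_1+1$ about the centers are the \emph{cores}.
They are pairwise disjoint, and they project to finitely many disjoint embedded balls in $\Hyp^n/\Gamma$.

Let $h$ be an integer valued height function on the complement of the hyperplanes in $\A$ that increases by $1$ each time a hyperplane is crossed in the positive direction.
For $t\in\Z$ let
\[
L_t\defeq\overline{\{h\ge t\}}\cap\overline{\{h<t\}}\text{.}
\]
Inside a ball with chart $g$, the set $L_t$ is empty or agrees with some $gL_{I,s}$.

Let $c$ be a center and $g$ a chart for $B(c,R)$.
By~\eqref{eq:deep}, each non-empty intersection of hyperplanes $gH_i$ passes within distance $r_2-1$ of $c$.
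These intersections are totally geodesic, so they are transverse to all spheres about $c$ of radius at least $r_2$, including the sphere at infinity.
Thom's first isotopy lemma, applied to the radial function in the Klein model centered at $c$, now shows the following.
\begin{itemize}
\item[$(*)$] For $r_2\le r<R$, the part of $L_t$ between the spheres of radii $r_2$ and $r$ about $c$ is a product $Y\times[r_2,r]$, where $Y$ is empty or homeomorphic to the corresponding $Y_{I,s}$.
\end{itemize}
Let $c_0$ be the center in the class of $o$.
The identity is a chart for $B(c_0,R)$, with $I=[m]$.
Fix the value of $t$ for which $L_t$ agrees with $L_{[m],1}$ in this ball.

\subsection{The level set}

Let $W$ be the union of $L_t$ and all the cores that meet it, and let $W_0$ be the component of $W$ containing $c_0$.
These sets are subanalytic, so they can be triangulated.

\begin{lemma}\label{lem:local}
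There is a function $\vartheta$, depending only on the model, such that whenever $\vartheta(r)\le R/4$, each ball of radius $r$ lies in a closed ball of radius at most $\vartheta(r)$ whose intersection with $W$ is empty or contractible.
\end{lemma}

\begin{proof}
Starting from the given ball $B_0$, we construct closed balls $B_0\subseteq B_1\subseteq\cdots$, the radius of each being bounded in terms of the previous one.
Suppose $B_j$ meets a core, or the members of $\A$ meeting $B_j$ are not concurrent.
By~\eqref{eq:deep}, $B_j$ then lies in a ball about a center whose radius is bounded and at least $r_2$.
This ball meets no other core, so by $(*)$ its intersection with $W$ is empty or deformation retracts to the core, and we stop.

Otherwise, use (a) to choose $B_{j+1}\supseteq B_j$ of bounded radius, centered at a common point of the hyperplanes meeting $B_j$.
If $B_{j+1}$ meets no core and no additional hyperplane, then $W\cap B_{j+1}$ is empty or a cone on the center, and we stop.
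If not, we repeat.
A concurrent family has at most $n$ members, so the process stops within $n+2$ steps.
\end{proof}

\begin{lemma}\label{lem:global}
The set $W_0$ is quasiconvex in $\Hyp^n$ and contractible.
\end{lemma}

\begin{proof}
Each $L_{I,s}$ is a finite union of convex sets, and hence is quasiconvex.
There are finitely many of them, and the cores have constant radius.
So there is a constant $C$ such that the geodesic between any $x,y\in W$ with $d(x,y)\le R/2$ stays within distance $C$ of $W$.
Call a sequence of points of $W$ a \emph{chain} if consecutive points are within distance $2C+1$.
Then such $x$ and $y$ are joined by a chain with at most $d(x,y)+1$ steps.
By Lemma~\ref{lem:local}, every chain stays in one component of $W$.

Now join two arbitrary points of $W_0$ by a chain with as few steps as possible.
By the above, it is a local quasigeodesic, with multiplicative and additive errors independent of $R$, on a scale proportional to $R$.
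For large $R$, the local-to-global principle and the stability of quasigeodesics \cite[Chapter~3]{CDP90} show that $W_0$ is $C'$-quasiconvex for a constant $C'$.

Consider a map $S^j\to W_0$ with $j\le n$.
Extend it over the disk by coning along geodesics from a point of its image.
The extension stays within distance $C'$ of $W_0$.
Triangulate the disk so that the images of the simplices have diameter at most $1$, and move the image of each interior vertex to a point of $W_0$ within distance $C'$.
Now extend over the simplices not contained in the boundary, by induction on dimension, using Lemma~\ref{lem:local}.
There are at most $n+1$ rounds, and in each round the diameters involved are bounded by a constant, so the lemma applies for large $R$.
Thus $W_0$ is $n$-connected.
It has dimension at most $n$, so it is contractible.
\end{proof}

\begin{theorem}[Walls with odd torsion exist]\label{thm:wall}
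There are a finite index subgroup $G\le\Gamma_0$ and a wall $\Sigma$ in $\Hyp^n/G$, whose group is a retract of $G$, such that $\tau_2(\Sigma)=0$ and $\tau_p(\Sigma)>0$.
\end{theorem}

\begin{proof}
For $\gamma\in\Gamma$ the difference $\xi(\gamma)=h\circ\gamma-h$ takes a single value, and $\xi\colon\Gamma\to\Z$ is a homomorphism.
The function $h$ varies by at most $m$ on each ball of radius $R$.
So $\gamma W=W$ if $\xi(\gamma)=0$, and $\gamma W\cap W=\emptyset$ if $\abs{\xi(\gamma)}>m$.
Let $\Gamma_1=\xi^{-1}((m+1)\Z)$ and $M_1=\Hyp^n/\Gamma_1$, and let $K_0$ be the stabilizer of $W_0$ in $\Gamma_1$.
Then $W_0/K_0$ is a component of the compact set $\Gamma_1W/\Gamma_1\subseteq M_1$.
By Lemma~\ref{lem:global} it is aspherical, and its fundamental group $K_0$ is quasiconvex in $\Gamma_1$.

Let $M_1^\circ$ be the complement in $M_1$ of the images of the open cores.
Let $\Sigma_1,\dots,\Sigma_l$ be the components of the intersection of $(W_0\cap L_t)/K_0$ with $M_1^\circ$.
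By $(*)$ these are compact, properly embedded, bicollared hypersurfaces, and each of their boundary components is homeomorphic to a component of some $Y_{I,s}$.
The space $W_0/K_0$ is the union of the $\Sigma_i$ and finitely many balls, each of which meets $\bigcup_i\Sigma_i$ in a union of boundary components.
Up to homotopy, we can replace each ball by cones on these boundary components, with the cone points joined by a tree.
Hence $W_0/K_0$ is homotopy equivalent to a wedge of $\widehat{\Sigma}_1,\dots,\widehat{\Sigma}_l$ and some circles.
So each $\widehat{\Sigma}_i$ is aspherical, and its fundamental group is a free factor of $K_0$, and therefore quasiconvex.
In other words, each $\Sigma_i$ is a wall.

By Lemma~\ref{lem:links}, we have $\tau_2(\Sigma_i)=0$ for all $i$.
All the components of $Y_{[m],1}$ occur on the core about $c_0$, so some $\Sigma=\Sigma_i$ has $\tau_p(\Sigma)>0$.
By Citation~\ref{cit:special}, the group of $\Sigma$ is a retract of a finite index subgroup $G\le\Gamma_1$, and $\Sigma$ lifts homeomorphically to a wall in $\Hyp^n/G$ with the same group.
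\end{proof}

\section{Applications}\label{sec:apps}

We can now prove the results stated in the introduction.
For a finite cover $M$ of $\Hyp^n/\Gamma_0$, and our fixed odd prime $p$, set
\[
\mathcal{U}(M)\defeq\{\psi\in H^1(M;\R)\mid\chi_{\Field_2}(\psi)\ne\chi_{\Field_p}(\psi)\}\text{.}
\]
By Lemma~\ref{lem:chi} this is an open cone, and for every finite cover $M'\to M$ the pullback of $\mathcal{U}(M)$ is contained in $\mathcal{U}(M')$.

\begin{theorem}\label{thm:main}
Let $n=2k+1\ge 5$.
Every closed arithmetic hyperbolic $n$-manifold of simplest type has a finite cover $M$ for which $\mathcal{U}(M)$ is non-empty.
For every finite cover $M'\to M$, the open cone $\mathcal{U}(M')$ contains no fibered class, and no rational class with kernel of type $\FP_k$.
In particular, no class in $\mathcal{U}(M)$ is virtually quasi-fibered.
\end{theorem}

\begin{proof}
Let $M=\Hyp^n/G$ and $\Sigma$ be as in Theorem~\ref{thm:wall}, and let $\varphi$ be the dual class of $\Sigma$.
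Theorem~\ref{thm:norm} gives
\[
(-1)^k\chi_{\Field_p}(\varphi)\le r(\Sigma)-\tau_p(\Sigma)<r(\Sigma)=(-1)^k\chi_{\Field_2}(\varphi)\text{,}
\]
so $\varphi\in\mathcal{U}(M)$.

A rational class in $\mathcal{U}(M')$ is non-zero, so it can be rescaled to an epimorphism $\psi\colon\pi_1(M')\to\Z$ lying in $\mathcal{U}(M')$.
If its kernel were of type $\FP_k$, then Lemmas~\ref{lem:half} and~\ref{lem:chi}(4) would give $\chi_{\Field_2}(\psi)=\chi_{\Field_p}(\psi)$, a contradiction.
Finally, the fibered classes form an open set.
So if $\mathcal{U}(M')$ contained a fibered class then it would contain a rational one, and the kernel of that class would be the fundamental group of a closed aspherical manifold, hence of type $\FP_k$.
\end{proof}

\begin{theorem}\label{thm:kernels}
Let $n=2k+1\ge 5$ and let $p$ be an odd prime.
The fundamental group of any closed arithmetic hyperbolic $n$-manifold of simplest type has a finite index subgroup that maps onto $\Z$ with a kernel $N$ such that
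\begin{enumerate}
\item over every field $\Field$, the group $N$ is of type $\FP(\Field)$ and satisfies Poincar\'e duality of dimension $n-1$,
\item the Euler characteristics of $H_*(N;\Field_2)$ and $H_*(N;\Field_p)$ are different, and
\item $N$ is not of type $\FP_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
We treat all fields at once as in \cite{FIK25}, taking care to stay inside the cones $\mathcal{U}$.
Let $M$ be as in Theorem~\ref{thm:main}.
By Citations~\ref{cit:chen} and~\ref{cit:KF}, there are a finite cover $M_1\to M$, with fundamental group $G_1$, and a class $\psi_1\in\mathcal{U}(M_1)$ with $\pm\psi_1\in\Sigma^n(G_1;\Q)$.
The two chain endomorphisms provided by Citation~\ref{cit:sigma} involve only finitely many rational numbers, so $\pm\psi_1\in\Sigma^n(G_1;\Z[1/d])$ for some $d\ge 1$.

These conditions on a class are open, and they are preserved by pulling back to finite covers.
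So we can apply Citation~\ref{cit:KF} over $\Field_\ell$ for each prime $\ell$ dividing $d$ in turn, each time keeping all the conditions achieved so far.
We end with a finite cover $M'$, with fundamental group $G'$, and a non-empty open cone of classes $\psi\in\mathcal{U}(M')$ such that $\pm\psi$ lie in $\Sigma^n(G';\Z[1/d])$ and in $\Sigma^n(G';\Field_\ell)$ for all these $\ell$.
Choose an epimorphism $\psi\colon G'\to\Z$ in this cone, and let $N$ be its kernel.

Every field $\Field$ is an algebra over $\Z[1/d]$ or over one of the $\Field_\ell$.
So $N$ is of type $\FP_n(\Field)$, and hence of type $\FP(\Field)$.
The spectral sequence of the extension $1\to N\to G'\to\Z\to 1$ then gives $H^j(N;\Field N)\cong H^{j+1}(G';\Field G')$, which is $\Field$ for $j=n-1$ and zero otherwise.
This proves (1).
Part (2) follows from Lemma~\ref{lem:chi}(4), since $\psi\in\mathcal{U}(M')$, and part (3) follows from Theorem~\ref{thm:main}.
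\end{proof}

\begin{remark}
The proof shows what is special about dimension $3$.
There $k=1$, so the group $H_{k-1}(\partial\Sigma;\Z)$ is free and every $\tau_p$ is zero.
Already in dimension $5$ the links of a wall are $3$-manifolds embedded in $S^4$, and these can have torsion in their first homology.
Theorem~\ref{thm:main} leaves open the possibility that some finite cover $M'$ has a fibered class outside $\mathcal{U}(M')$, but any construction of such a class has to avoid these cones for all odd primes.
\end{remark}

\begin{thebibliography}{BHW11}

\bibitem[Ago08]{Agol08} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem[Ago13]{Agol13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[AS16]{AS16} N.~Alon and J.~H.~Spencer, \emph{The probabilistic method}, fourth edition, Wiley, 2016.

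\bibitem[AOS21]{AOS21} G.~Avramidi, B.~Okun, and K.~Schreve, \emph{Mod $p$ and torsion homology growth in nonpositive curvature}, Invent. Math. \textbf{226} (2021), 711--723.

\bibitem[AOS24]{AOS24} G.~Avramidi, B.~Okun, and K.~Schreve, \emph{Homology growth, hyperbolization, and fibering}, Geom. Funct. Anal. \textbf{34} (2024), 303--376.

\bibitem[BHW11]{BHW11} N.~Bergeron, F.~Haglund, and D.~T.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. (2) \textbf{83} (2011), 431--448.

\bibitem[BR88]{BR88} R.~Bieri and B.~Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. \textbf{63} (1988), 464--497.

\bibitem[Che26]{Chen26} J.~G.~Chen, \emph{The $\mathbb{F}_p$-Singer conjecture for hyperbolic manifolds}, arXiv:2612.35185.

\bibitem[Cho26]{Choi26} S.~Choi, \emph{Singer vanishing and Gal's conjecture}, arXiv:2612.19833.

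\bibitem[Coh06]{Cohn06} P.~M.~Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[CDP90]{CDP90} M.~Coornaert, T.~Delzant, and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Mathematics 1441, Springer, 1990.

\bibitem[Fis24]{Fisher24} S.~P.~Fisher, \emph{Improved algebraic fibrings}, Compos. Math. \textbf{160} (2024), 2203--2227.

\bibitem[FIK25]{FIK25} S.~P.~Fisher, G.~Italiano, and D.~Kielak, \emph{Virtual fibring of Poincar\'e-duality groups}, preprint, 2025.

\bibitem[FL19]{FL19} S.~Friedl and W.~L\"uck, \emph{$L^2$-Euler characteristics and the Thurston norm}, Proc. Lond. Math. Soc. (3) \textbf{118} (2019), 857--900.

\bibitem[GS83]{GS83} M.~Goresky and P.~Siegel, \emph{Linking pairings on singular spaces}, Comment. Math. Helv. \textbf{58} (1983), 96--110.

\bibitem[Gr\"a20]{Grater20} J.~Gr\"ater, \emph{Free division rings of fractions of crossed products of groups with Conradian left-orders}, Forum Math. \textbf{32} (2020), 739--772.

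\bibitem[Guo26]{Guo26} L.~Guo, \emph{Infinitely many commensurability classes of hyperbolic $7$-manifolds that fiber over the circle}, arXiv:2611.30871.

\bibitem[HW08]{HW08} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem[HK07]{HK07} J.~A.~Hillman and D.~H.~Kochloukova, \emph{Finiteness conditions and $PD_r$-group covers of $PD_n$-complexes}, Math. Z. \textbf{256} (2007), 45--56.

\bibitem[Hug70]{Hughes70} I.~Hughes, \emph{Division rings of fractions for group rings}, Comm. Pure Appl. Math. \textbf{23} (1970), 181--188.

\bibitem[IMM23]{IMM23} G.~Italiano, B.~Martelli, and M.~Migliorini, \emph{Hyperbolic $5$-manifolds that fiber over $S^1$}, Invent. Math. \textbf{231} (2023), 1--38.

\bibitem[JZ21]{Jaikin21} A.~Jaikin-Zapirain, \emph{The universality of Hughes-free division rings}, Selecta Math. (N.S.) \textbf{27} (2021), Paper No.~74.

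\bibitem[JNW21]{JNW21} K.~Jankiewicz, S.~Norin, and D.~T.~Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu \textbf{20} (2021), 957--987.

\bibitem[Kie20]{Kielak20} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

\bibitem[Kie25]{Kielak25} D.~Kielak, \emph{Virtual fibring of manifolds and groups}, arXiv:2510.01805.

\bibitem[Kro21]{Kropholler21} R.~Kropholler, \emph{Constructing groups of type $FP_2$ over fields but not over the integers}, preprint, 2021.

\bibitem[Mil76]{Millson76} J.~J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. (2) \textbf{104} (1976), 235--247.

\bibitem[Min06]{Minasyan06} A.~Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra \textbf{304} (2006), 1090--1100.

\bibitem[OS16]{OS16} B.~Okun and K.~Schreve, \emph{The $L^2$-(co)homology of groups with hierarchies}, Algebr. Geom. Topol. \textbf{16} (2016), 2549--2569.

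\bibitem[SZ21]{SZ21} E.~Schesler and M.~C.~B.~Zaremsky, \emph{Random subcomplexes of finite buildings, and fibering of commutator subgroups of right-angled Coxeter groups}, arXiv:2107.10958.

\bibitem[Ste47]{Steenrod47} N.~E.~Steenrod, \emph{Products of cocycles and extensions of mappings}, Ann. of Math. (2) \textbf{48} (1947), 290--320.

\bibitem[Zee65]{Zeeman65} E.~C.~Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. \textbf{115} (1965), 471--495.

\end{thebibliography}

\end{document}
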